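\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\w{\omega}
\def\RG{{\rm R}\Gamma}
\def\RcHom{{\rm R}{\mathcal H}om}
\def\Db{{\sf D}^b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\qgr}{qgr}

\begin{document}

\title[A non-commutative Castelnuovo theorem]{A Castelnuovo theorem for non-commutative projective surfaces}
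\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth non-commutative projective surface over $\CC$ with $H^1(X,\cO)=0$. Suppose $X$ contains a commutative anticanonical curve, which may be reducible, non-reduced and not ample. We prove that the function field of $X$ is either commutative or that of a quantum plane. Thus Artin's conjecture on the birational classification of surfaces holds for $X$. The same is true, with no curve given, if $X$ has negative canonical degree, a point, and a countable Grothendieck group. The proof attaches to $X$ a commutative rational surface $S$. When $X$ has an anticanonical curve and is not birationally commutative, the derived categories of $X$ and $S$ differ only in the way one exceptional object is attached.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\CC$ throughout.

\subsection{}
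For a noetherian connected graded algebra $A$, let $\qgr A$ be the category of finitely generated graded left modules modulo the finite dimensional ones. Smith \cite{Sm} found a regular algebra of dimension three for which $\qgr A$ is the category of coherent sheaves on the del Pezzo surface of degree six. For a general graded domain of GK-dimension three, $X=\qgr A$ is not commutative. The central problem of the subject is to decide how far from commutative geometry it can be.

The {\sf function field} $D$ of $X$ is the degree zero part of the graded quotient ring of $A$. A {\sf quantum plane} is $\qgr B$ for a quadratic Artin-Schelter regular algebra $B$ of dimension three. Artin \cite{Ar} conjectured that one of the following holds:
\begin{itemize}
\item $D$ is finite over its center;
\item $D$ is the function field of a quantum plane;
\item $D$ is $F(t;\sigma)$ or $F(t;\delta)$, where $F$ is the function field of a curve.
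\end{itemize}
The second case corresponds to the rational surfaces, which classically are recognized by Castelnuovo's criterion. We prove a non-commutative criterion of the same kind.

\subsection{}
We call $X=\qgr A$ a {\sf smooth non-commutative projective surface} if
\begin{enumerate}
\item $A$ is a strongly noetherian connected graded domain, generated in degree one, with a balanced dualizing complex, and $\dim A_m$ grows quadratically;
\item $X$ has an auto-equivalence $\w$ such that $\w[2]$ is a Serre functor on $\Db(X)$.
\end{enumerate}
These are essentially a subset of the conditions of Chan and Nyman \cite{CN}. Write $\cO$ for the image of $A$ in $X$, and put
$$H^i(G)=\Ext^i(\cO,G),\quad h_G(m)=\dim H^0(G(m)),\quad \chi(G,G')=\sum(-1)^i\dim\Ext^i(G,G').$$
The {\sf rank} of $G$ is the dimension over $D$ of its generic fiber. We use three further notions.
\begin{itemize}
\item An {\sf anticanonical curve} is given by a graded ideal $I\subset A$ such that $I\otimes_A-\cong\w$ on $X$, and such that $A/I$ agrees in large degree with a twisted homogeneous coordinate ring $B(Y,\cL,\sigma)$. Here $Y$ is any projective scheme of dimension one and $\cL$ is $\sigma$-ample.
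\item A {\sf point} is a quotient $P$ of $\cO$ such that $\chi(G,P)=\chi(P,G)=\rank G$ for all $G\in X$. In other words, it is a point module with the intersection numbers of a classical point.
\item We write $K\cdot H<0$ if $h_\cO(m)-h_{\w\cO}(m)\to\infty$ as $m\to\infty$.
\end{itemize}

\subsection{}
Our main result is the following.

\begin{thm}\label{thm.main1}
Let $X$ be a smooth non-commutative projective surface with $H^1(\cO)=0$. Suppose that either
\begin{enumerate}
\item[(a)] $X$ has an anticanonical curve, or
\item[(b)] $K\cdot H<0$, $X$ has a point, and $K_0(X)$ is countable.
\end{enumerate}
Then the function field of $X$ is commutative or is isomorphic to the function field of a quantum plane. In particular, Artin's conjecture holds for $X$.
\end{thm}

It rests on a description of the derived category. We write $\cO^\perp\subset\Db(X)$ for the complexes with no cohomology, and use the same notation on commutative surfaces.

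\begin{thm}\label{thm.main2}
Let $X$ be as in Theorem \ref{thm.main1}, and suppose $D$ is not commutative. There is a commutative smooth projective rational surface $S$, with $-K_S$ effective, and a fully faithful functor
$$\Phi:\cO_S^\perp\longrightarrow\cO^\perp .$$
Every object of $\cO^\perp$ that is right orthogonal to the image of $\Phi$ has cohomology objects of rank zero. In case {\rm (a)}, $\Phi$ is an equivalence.
\end{thm}

The object $\cO$ is exceptional, and $\cO_S^\perp$ has a full exceptional collection by \cite{Or}. This gives the following.

\begin{cor}
Let $X$ be a smooth non-commutative projective surface with $H^1(\cO)=0$, an anticanonical curve, and a non-commutative function field. Then $\Db(X)$ has a full exceptional collection, and $K_0(X)\cong K_0(S)$.
\end{cor}

\subsection{Earlier work}
Artin, Tate, and Van den Bergh \cite{ATV1} classified the quantum planes using a cubic curve, and Van den Bergh \cite{VdB1,VdB2} constructed blow-ups and quadrics. Presotto and Van den Bergh \cite{PV} constructed birational maps between quadrics and planes. Rains \cite{Ra} built non-commutative rational and ruled surfaces out of commutative anticanonical ones, and studied their birational geometry. In all these works the surfaces are given by a construction. For abstract surfaces, Chan and Nyman \cite{CN} construct a Mori contraction once a suitable rational curve is given. Theorem \ref{thm.main1} assumes no rational curve, no exceptional collection, no deformation to a commutative surface, and no ampleness of $\w^{-1}$.

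The surface $S$ is the moduli space of deformations of the ideal of a point. Such spaces were studied for quantum planes by Nevins and Stafford \cite{NS} and by de Naeghel and Van den Bergh \cite{NV}, and by Rains for his surfaces. Describing the diagonal of a moduli space by an Ext complex is an idea of Ellingsrud and Str{\o}mme \cite{ES} and Markman \cite{Ma}. That $\cO^\perp$ should be insensitive to non-commutative deformations is suggested by Kuznetsov's computations of Hochschild cohomology \cite{Ku}.

We do not prove all of Artin's conjecture. Singular surfaces and surfaces with $H^1(\cO)\neq0$ are not treated, and we do not show that a surface which is not finite over its center must satisfy (a) or (b).

\section{Recognizing the function field of a quantum plane}

\subsection{}
We need three facts about quadratic Artin-Schelter regular algebras $B$ of dimension three. Let $b$ be a column vector whose entries are a basis of $B_1$.
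\begin{enumerate}
\item[(Q1)] There is a $3\times3$ matrix $N$ over $B_1$ such that the entries of $Nb$, and those of $b^{\sf T}N$, are bases for the relations of $B$ \cite{AS}.
\item[(Q2)] $B$ is a noetherian domain with Hilbert series $(1-t)^{-3}$. Either $B=B(\PP^2,\cO(1),\sigma)$, or there is a normal element $g\in B_3$ such that $B/gB$ is a twisted homogeneous coordinate ring of a cubic divisor \cite{ATV1,ATV2}.
\item[(Q3)] Let $U,V,W$ have dimension three. Call a tensor in $U\otimes V\otimes W$ {\sf non-degenerate} if its contraction with any non-zero functional on any one factor has rank at least two. For such a tensor there is an algebra $B$, and there are isomorphisms $V\cong B_1\cong W$, that carry the image of $U^*\to V\otimes W$ to the relations of $B$. This is the classification of quadratic regular $\mathbb Z$-algebras by Bondal and Polishchuk \cite{BP}; see also \cite[Sect.~11]{SV} and \cite[Sect.~3]{VdB2}.
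\end{enumerate}

\begin{prop}\label{prop.recog}
Let $D$ be a non-commutative division algebra, $V$ a vector space of dimension three, and $x:V\to D$ a linear map such that the ratios $x(v)x(v')^{-1}$ generate $D$ as a division algebra. Let $M$ be a $3\times 3$ matrix over $V$ whose determinant in ${\rm Sym}^3V$ is non-zero. If the matrix $x(M)$ is not invertible, then $D$ is the function field of a quantum plane.
\end{prop}

\begin{proof}
A division algebra generated by one element is commutative, so $x$ is injective.

{\it Step 1: the tensor $M\in\CC^3\otimes V\otimes\CC^3$ is non-degenerate.}
Suppose a contraction on the first factor has rank at most one. After row and column operations over $\CC$, the first row of $M$ is $(v,0,0)$ with $v\ne0$. The complementary $2\times2$ block $M'$ has non-zero determinant, and $x(M')$ is not invertible. The four entries of $M'$ are linearly dependent, so after further operations $M'$ has a zero entry or is symmetric. A zero entry would make $x(M')$ invertible. Hence, for some non-zero $a,z\in D$,
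$$x(M')=\begin{pmatrix}a&za\\ za&z^2a\end{pmatrix}.$$
If $a,za,z^2a$ are linearly independent, then $z$ generates $D$. If they are dependent, then $z\in\CC$ and $\det M'=0$. Both are impossible. The third factor is treated in the same way.

Suppose a contraction on $V$ has rank at most one. In suitable bases, $M=v_0E+M_1(v_1,v_2)$, where $E$ is zero or the matrix unit $E_{11}$. We may multiply $x$ on the right by a unit so that $x(v_2)=1$. Put $z=x(v_1)$ and $w=x(v_0)$. Then $z$ is transcendental and $w\notin\CC(z)$. As $\det M\ne0$, there is $c\in\CC$ such that $M_2=cE+M_1(z,1)$ is invertible over $\CC(z)$. Now $x(M)=M_2+(w-c)E$. This can only fail to be invertible if $1+(w-c)(M_2^{-1})_{11}=0$, which would put $w$ in $\CC(z)$.

{\it Step 2: a point module with coefficients in $D$.}
Choose a non-zero column vector over $D$ that is killed by $x(M)$. By (Q3) there is an algebra $B$ such that $x$ and this vector give non-zero linear maps $\varphi_0,\varphi_1:B_1\to D$ whose product $\varphi_0\varphi_1:B_1\otimes B_1\to D$ kills the relations.

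Suppose $\varphi_{n-1}\ne0$ and $\varphi_{n-1}\varphi_n$ kills the relations. By (Q1), $\varphi_n(N)$ is not invertible. So there is $\varphi_{n+1}\neq0$ with $\varphi_n(N)\varphi_{n+1}(b)=0$, and then $\varphi_n\varphi_{n+1}$ kills the relations. We obtain a graded $(D,B)$-bimodule
$$\Pi=\bigoplus_{n\ge0}De_n,\qquad e_nu=\varphi_n(u)e_{n+1}\quad(u\in B_1).$$
No non-zero element of $\Pi$ is killed by $B_1$, and every non-zero graded sub-bimodule contains $\Pi_{\ge n}$ for some $n$.

{\it Step 3: $B\ne B(\PP^2,\cO(1),\sigma)$ and $\Pi g\ne0$.}
Otherwise $\Pi$ is a module over a twisted homogeneous coordinate ring $B(Z,\cL,\sigma)$. By \cite{AV} it embeds in the module of sections of a quasi-coherent sheaf $\cP$ on $Z$. The algebra $D$ acts on $\cP$, and $\cP$ has no proper non-zero $D$-stable subsheaf. Choose $c\in B_1$ with $\varphi_0(c)\ne0$. Multiplication $c:\cP\to\cP\otimes\cL$ is non-zero and $D$-linear, hence an isomorphism. The endomorphisms $c^{-1}u$ of $\cP$, for $u\in B_1$, commute with each other, and $c^{-1}u$ sends $e_0$ to $\varphi_0(u)\varphi_0(c)^{-1}e_0$. So the generators of $D$ commute, a contradiction.

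{\it Step 4.}
If $e_ng=0$ for one $n$, then normality of $g$ gives $e_mg=0$ for all $m\ge n$, and then for all $m$. Hence $e_ng\ne0$ for all $n$. The ring $\Lambda=B[g^{-1}]_0$ therefore acts on $De_0$, and we get a homomorphism $\psi:\Lambda\to D$ with $e_0\lambda=\psi(\lambda)e_0$. If $d\in B_2$ and $e_1d\ne0$, then
$$\psi(udg^{-1})\,\psi(cdg^{-1})^{-1}=\varphi_0(u)\varphi_0(c)^{-1}.$$
So the image of $\psi$ generates $D$.

Now $\Lambda$ is a finitely generated noetherian domain of GK-dimension two, whose quotient ring is the function field of $\qgr B$. If $\ker\psi\ne0$, the image of $\psi$ is a finitely generated domain of GK-dimension at most one. It is then commutative by \cite{SW} and Tsen's theorem. Hence $\psi$ is injective and $D$ is the quotient ring of $\Lambda$.
\end{proof}

\section{The commutative surface $S$}

From now on $X$ satisfies the hypotheses of Theorem \ref{thm.main1}.

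\subsection{}
Let $Q$ be the graded quotient ring of $A$. The generic fiber
$$\rho(G)=(Q\otimes_AG)_0$$
is an exact functor from $X$ to left $D$-vector spaces. We call $G$ {\sf torsion} if $\rho(G)=0$. A non-zero map between torsion-free objects of rank one is injective. It is an isomorphism if their Hilbert functions agree in large degree. In particular, such objects have only scalar endomorphisms.

Serre's finiteness and vanishing theorems hold in $X$ \cite{AZ1}, and $\Ext^i=0$ for $i>2$ by duality. We also use two results on strongly noetherian algebras.
\begin{itemize}
\item Generic flatness holds for finitely generated $A\otimes R$-modules, when $R$ is a finitely generated commutative domain \cite{ASZ}.
\item The graded quotients of a finitely generated module that have a fixed Hilbert function are parametrized by a projective scheme \cite[Thm.~E4.3]{AZ2}.
\end{itemize}

\subsection{Families}
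A {\sf family} over a quasi-projective scheme $T$ is a locally finitely generated graded $A\otimes\cO_T$-module $\cM$ whose homogeneous components are vector bundles. We write $M_t$ for the object of $X$ defined by the fiber $\cM_t$.

A family has a resolution by finite sums of modules $A(-a)\otimes\cE$, with $\cE$ a vector bundle, and the resolution remains exact on fibers. Its first few terms give an $n$ such that, for all $t$ and all $a\ge n$,
$$(\cM_t)_a=H^0(M_t(a)),\qquad H^{>0}(M_t(a))=0 .$$
We always replace $\cM$ by such a truncation $\cM_{\ge n}$.

Given a second family $\cM'$, resolve a high truncation of $\cM$ and apply ${\mathcal H}om(-,\cM')$. The result is a perfect complex $\RcHom(\cM,\cM')$ on $T$. It commutes with base change and has fibers $\RHom(M_t,M'_t)$. In particular, $\chi(M_t,M'_t)$ is locally constant.

The objects $F$ with $\End F=\CC$ have a moduli space, which is an algebraic space locally of finite type. It is constructed as for simple sheaves. Near $F$ it is the quotient, by a free action of ${\rm PGL}_r$, of an open subscheme of the Hilbert scheme of quotients of $A(-n)^r$, where $n\gg0$ and $r=h_F(n)$. Its tangent space at $F$ is $\Ext^1(F,F)$, and it is smooth there if $\Ext^2(F,F)=0$.

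\begin{lem}\label{lem.open}
Let $\cM$ be a family over a variety $T$, with fibers of rank one, and suppose one fiber is torsion-free. Then over a dense open subset of $T$ there is a map $\cM_{\geq n}\to A(l)\otimes\cO_T$, for some $l$ and $n$, that is injective on every fiber. Consequently, torsion-freeness is an open condition in families of rank one.
\end{lem}

\begin{proof}
For each $j$ and $m$, consider the set of $t$ such that $av=0$ for some non-zero $a\in A_m$ and $v\in(\cM_t)_j$. It is a proper closed subset. So a very general $M_t$ is torsion-free, and embeds in some $\cO(l)$. By semicontinuity and the uncountability of $\CC$, there is one $l$ with $\Hom(M_t,\cO(l))\ne0$ for all $t$.

After shrinking $T$ and truncating, we get a map $\cM\to A(l)\otimes\cO_T$ that is non-zero on each $M_t$. It is injective on a very general fiber. Shrink $T$ again so that the cokernel is flat. The kernel is then a family whose formation commutes with taking fibers, so it is zero. The last assertion follows by applying the first to all irreducible closed subsets of the base.
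\end{proof}

\subsection{The anticanonical curve}
In case (a), $\qgr A/I$ is equivalent to ${\sf coh}\,Y$ by \cite{AV}. The inclusion $i_*:{\sf coh}\,Y\to X$ has the left adjoint $i^*G=G/IG$, and there is a triangle
\begin{equation}\label{eq.restr}
\w G\longrightarrow G\longrightarrow i_*Li^*G .
\end{equation}

\begin{lem}\label{lem.a}
In case {\rm (a)}, $K\cdot H<0$, $h^0(\cO_Y)=h^1(\cO_Y)=1$, and $i_*\cO_y$ is a point of $X$ for every $y\in Y$.
\end{lem}

\begin{proof}
Use the sequence $0\to\w\cO\to\cO\to i_*\cO_Y\to0$. It shows that $K\cdot H<0$ and $H^0(\w\cO)=0$. By duality, $H^2(\cO)=H^1(\w\cO)=0$ and $H^2(\w\cO)=\CC$. This gives the cohomology of $\cO_Y$. In particular, $Y$ is connected.

The complex $Li^*G$ is perfect, because $\Ext^j(G,i_*\cO_y)=0$ for $j>2$. Its rank $r(G)=\chi(G,i_*\cO_y)$ is therefore independent of $y$. The object $\w i_*\cO_y$ is simple and killed by $I$, so it is $i_*\cO_{y'}$ for some $y'$. By duality, $\chi(i_*\cO_y,G)=r(G)$ and $r(\w G)=r(G)$.

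It remains to show that $r=\rank$. The two agree on each $\cO(n)$, so it is enough to prove that $r(G)=0$ for $G$ torsion. Let $d>0$ be the degree of $\cL$. By \eqref{eq.restr} and Riemann-Roch on $Y$, for each $k\in\mathbb Z$,
$$0\le h_{\w^kG}(m)=h_G(m)-k\,r(G)\,d\,m+O(1)\qquad(m\to\infty).$$
But $G$ is a quotient of a finite sum of shifts of modules $A/Aa$ with $a\neq0$, so $\sum_{0\le m\le N}h_G(m)=O(N^2)$. As $k$ is arbitrary, $r(G)=0$.
\end{proof}

\subsection{Deforming the ideal of a point}
In both cases we now have $K\cdot H<0$ and a point $P$. In case (a) we take $P=i_*\cO_y$. Since $\rank\w G=\chi(P,\w G)=\chi(G,P)=\rank G$, the functor $\w$ preserves ranks and torsion-freeness. Since $K\cdot H<0$, we have $H^2(\cO)=\Hom(\cO,\w\cO)^*=0$. Thus $\cO$ is exceptional.

Put $F_0=\ker(\cO\to P)$. The rank, being $\chi(-,P)$, is locally constant in families. So by Lemma \ref{lem.open} the torsion-free objects of rank one form an open subspace of the moduli space. Let $S$ be its connected component through $F_0$.

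\begin{lem}\label{lem.ext}
Let $F,F'\in S$. Then
\begin{enumerate}
\item $\RHom(\cO,F)=0$;
\item $\Ext^2(F,\cO)=0$ and $\chi(F,\cO)=0$;
\item $\Ext^2(F,F')=0$ and $\chi(F,F')=-1$;
\item $\Hom(F,F')\ne0$ only if $F\cong F'$.
\end{enumerate}
\end{lem}

\begin{proof}
Euler characteristics can be computed with $[F_0]=[\cO]-[P]$. This gives the stated values and $\chi(\cO,F)=0$. It also gives $h_F=h_\cO-1$ and $h_{\w F}=h_{\w\cO}-1$ in large degree. So (4) holds and there is no injection $\cO\to F$. As $K\cdot H<0$, neither $\cO$ nor $F'$ injects into $\w\cO$ or $\w F$. The remaining claims follow by duality.
\end{proof}

\begin{prop}\label{prop.S}
$S$ is a smooth projective surface and carries a universal family $\cF$.
\end{prop}

\begin{proof}
By Lemma \ref{lem.ext}, $S$ is smooth of dimension two, hence irreducible. Take two families of objects of $S$ over a common base. Near a point where their fibers are isomorphic, their $\RcHom$ has the form $\cO_T\to\cO_T^2$. By Lemma \ref{lem.ext}(4), the zero scheme of this map represents the locus where the families are locally isomorphic. That locus is thus a closed subscheme, so $S$ is separated.

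Apply Lemma \ref{lem.open} to a family over an \'etale chart $T$ of $S$. After shrinking $T$, the cokernel defines a morphism from $T$ to a Hilbert scheme of quotients of $A(l)_{\ge n}$. Let $\overline T$ be the closure of the image. It is a projective variety. The kernel of the universal quotient is a family over $\overline T$, and its fibers are submodules of $A(l)$, so they are {\it all} torsion-free. Hence we get a dominant morphism $\overline T\to S$. It is surjective because $S$ is separated, so $S$ is proper.

A smooth proper algebraic space of dimension two is projective \cite[Ch.~V]{Kn}. Finally, $\chi(F,P)=1$, so the determinant of $\RHom(F,P)$ is a line bundle of weight $-1$ on the moduli gerbe. The gerbe is therefore trivial, and a universal family exists.
\end{proof}

Let $Z\subset S$ be the closed set of those $t$ with $\Hom(F_t,\cO)\neq0$. It contains the point $t_0$ that corresponds to $F_0$. For $t\in Z$, choose an embedding $F_t\subset\cO$ and put $P_t=\cO/F_t$. The Hilbert function of $P_t$ is eventually $1$, so $P_t$ is simple. Also $H^0(P_t)=\CC$ by Lemma \ref{lem.ext}(1). Hence $P_t$ determines $F_t$, and the $P_t$ are pairwise non-isomorphic.

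\begin{lem}\label{lem.comm}
If $Z=S$, then $D$ is commutative.
\end{lem}

\begin{proof}
Over a dense open subset of $S$ the $P_t$ form a family, and a shifted truncation of it is a family of point modules. So the point scheme $Z'$ of $A$ has dimension at least two. By \cite[Thm.~1.1]{RZ} there is a homomorphism $A\to B(Z',\cL',\sigma')$, with $\cL'$ a $\sigma'$-ample line bundle, that is surjective in large degree. The target has GK-dimension at least three \cite{Ke}, whereas a proper factor of $A$ has GK-dimension at most two. So the homomorphism is injective, and $D$ consists of ratios of sections of line bundles on $Z'$.
\end{proof}

{\it For the rest of the paper $D$ is not commutative.} Thus $Z\ne S$.

\subsection{The diagonal}
Let $\Delta\subset S\times S$ be the diagonal and let $\cK=\RcHom(p_1^*\cF,p_2^*\cF)$.

\begin{prop}\label{prop.diag}
After tensoring $\cF$ with a line bundle on $S$, we have
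$$\cK\cong\cI_\Delta\otimes p_1^*\w_S^{-1}[-1].$$
\end{prop}

\begin{proof}
By Lemma \ref{lem.ext}, off $\Delta$ the complex $\cK$ is a line bundle in degree one. Near a point of $\Delta$ it has the form $\cO\to\cO^2$, with zero scheme $\Delta$, as in the proof of Proposition \ref{prop.S}. So $\cK\cong\cI_\Delta\otimes\cM[-1]$ for a line bundle $\cM$. The derived restriction of $\cK$ to $\Delta$ has $\mathcal H^0=\cO_S$, generated by the identity. Since ${\mathcal T}or_1(\cI_\Delta,\cO_\Delta)=\w_S$, it follows that $\cM|_\Delta\cong\w_S^{-1}$.

It is now enough to show that $\cM\cong\cM_1\boxtimes\cM_2$ for line bundles $\cM_i$ on $S$. Indeed, we can then replace $\cF$ by $\cF\otimes\cM_2^{-1}$.

{\it Case} (b). The line bundle $\cM^{-1}|_{S\times t}=\det\RcHom(\cF,F_t)$ depends only on the class of $F_t$ in $K_0(X)$. So the morphism $S\to\Pic S$ that it defines has countable image, and is constant. The see-saw principle gives the result.

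{\it Case} (a). Let $U=S\setminus Z$ and $t\in U$. The kernel of $\w F_t\to F_t$ is killed by $I$, so it is torsion, and hence zero. Thus $Li^*F_t=i^*F_t$ is a sheaf on $Y$, and it is perfect of rank one.

By Lemma \ref{lem.ext}, $\RHom(F_t,\cO)=0$, so $\w F_t$ has no cohomology. Neither has $F_t$, so by \eqref{eq.restr} neither has $i^*F_t$. In particular, $i^*F_t$ has no subsheaf of finite length. By the Auslander-Buchsbaum formula it is a line bundle.

For $s,t\in U$, \eqref{eq.restr} gives an exact sequence
\begin{equation}\label{eq.les}
\Ext^1(F_s,F_t)\to H^1\big(Y,(i^*F_s)^{-1}\otimes i^*F_t\big)\to\Hom(F_t,F_s)^*\to0 .
\end{equation}
When $s=t$ the last two terms are one-dimensional, so the first map is zero. That map is the derivative of the morphism $U\to\Pic Y$, $t\mapsto i^*F_t$. This morphism is therefore constant. As $h^0(\cO_Y)=1$, the family $i^*\cF|_U$ is the exterior product of a line bundle on $Y$ and a line bundle $\cE$ on $U$.

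When $s\ne t$, the first map in \eqref{eq.les} is a surjection between one-dimensional spaces. In families, this gives $\cM\cong\cE^{-1}\boxtimes\cE$ on $(U\times U)\setminus\Delta$, and hence on $U\times U$. Every divisor in the complement of $U\times U$ is pulled back from one factor. So $\cM$ is an exterior product on $S\times S$.
\end{proof}

\section{Comparing the derived categories of $S$ and $X$}

\subsection{}
Normalize $\cF$ as in Proposition \ref{prop.diag}. Define $\Phi:\Db(S)\to\Db(X)$ and $\Psi:\Db(X)\to\Db(S)$ by
$$\Phi(N)=\RG(S,\cF\otimes N),\qquad\Psi(E)=\RcHom(\cF,E)\otimes\w_S[2].$$
Resolving $\cF$ by modules $A(-a)\otimes\cE$ and using Serre duality on $S$ shows that $\Psi$ is right adjoint to $\Phi$. In the same way,
$$\RHom(G,\Phi N)=\RG\big(S,\RcHom(G,\cF)\otimes N\big).$$
In particular, $\Phi$ takes values in $\cO^\perp$.

\begin{prop}\label{prop.ff}
The functor $\Psi$ takes values in $\cO_S^\perp$, and $\Phi$ is fully faithful on $\cO_S^\perp$. Moreover $\Phi(\cO_S)=0$, $H^1(\cO_S)=H^2(\cO_S)=0$, and $\Psi$ kills the cone of the counit $\Phi\Psi E\to E$ for every $E$.
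\end{prop}

\begin{proof}
By Proposition \ref{prop.diag}, $\Psi\Phi$ is the integral functor with kernel $\cI_\Delta[1]$. The unit of the adjunction comes from a non-zero map of kernels $\cO_\Delta\to\cI_\Delta[1]$. The space of such maps is spanned by the connecting map of $0\to\cI_\Delta\to\cO_{S\times S}\to\cO_\Delta\to0$. So for each $N$ there is a triangle
$$\RG(S,N)\otimes\cO_S\longrightarrow N\longrightarrow\Psi\Phi N$$
whose maps are the evaluation and a non-zero multiple of the unit. Hence the unit is an isomorphism on $\cO_S^\perp$.

If $N=\Psi E$, the unit is a split monomorphism. The evaluation is then zero, which forces $\RG(S,N)=0$. Applied to $\Psi(F_t)=\cI_t[1]$, where $\cI_t$ is the ideal of $t$, this gives the cohomology of $\cO_S$. Next, $\End(\Phi\cO_S)=H^0(S,\Psi\Phi\cO_S)=0$. Finally, $\Psi$ applied to the counit is left inverse to the unit of $\Psi E$, so it is an isomorphism.
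\end{proof}

\subsection{}
By Lemma \ref{lem.ext}(2), $\RcHom(\cF,\cO)$ is represented by a map between vector bundles of equal rank, and this map degenerates exactly on $Z$. Therefore
$$\Psi(\cO)=\cN[1],$$
where $\cN$ is a non-zero sheaf of pure dimension one with support $Z$. In particular, $Z$ is a curve. By Proposition \ref{prop.ff}, $\cN$ has no cohomology.

\begin{prop}\label{prop.rat}
For $N\in\Db(S)$ we have
\begin{equation}\label{eq.rank}
\rank\Phi(N)=\chi(S,N)-\rank N .
\end{equation}
The surface $S$ is rational and $c_1(\cN)=-K_S$.
\end{prop}

\begin{proof}
Since $\RcHom(\cO,\cF)=0$, we have $\RcHom(P,\cF)=\RcHom(F_0,\cF)[-1]=\cI_{t_0}[-2]$. This gives \eqref{eq.rank}, because $\rank\Phi(N)=\chi(P,\Phi N)$.

We also have $\rank\Phi(N)=\chi(\Phi N,P)=\chi(N,\Psi P)$. So $\Psi P$ is numerically equivalent to $[\w_S]-[\cO_{t_0}]$. Adding $[\Psi F_0]=-[\cI_{t_0}]$ shows that $[\cN]$ is numerically equivalent to $[\cO_S]-[\w_S]$.

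Hence $-K_S$ is numerically equivalent to a non-zero effective divisor, and all plurigenera of $S$ vanish. As $H^1(\cO_S)=0$, the classical theorem of Castelnuovo shows that $S$ is rational. On a rational surface numerical and linear equivalence agree.
\end{proof}

\begin{lem}\label{lem.ker}
If $\Psi E=0$, then $\rho(E)\cong\RHom(\cO,E)\otimes_\CC D[2]$.
\end{lem}

\begin{proof}
Suppose first that $\RHom(\cO,E)=0$. Then $\RHom(P_t,E)=0$ for all $t\in Z$. A noetherian object has only finitely many isomorphism classes of simple subobjects. So we can choose $t\in Z$ such that $\Hom(P_t,\mathcal H^jE)=0$ for all $j$. The spectral sequence with terms $\Ext^i(P_t,\mathcal H^jE)$ is concentrated in the columns $i=1,2$, so it degenerates, and all its terms vanish. Therefore $\rank\mathcal H^jE=\chi(P_t,\mathcal H^jE)=0$.

In general, duality and Lemma \ref{lem.ext}(1) give $\Psi(\w\cO)=0$. Duality also gives a map
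$$E\longrightarrow\RHom(E,\w\cO[2])^*\otimes\w\cO[2]=\RHom(\cO,E)\otimes\w\cO[2]$$
that becomes an isomorphism under $\RHom(\cO,-)$. Apply the first case to its cone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main2}]
Let $E\in\cO^\perp$ be right orthogonal to $\Phi(\cO_S^\perp)$. Since $\Psi E\in\cO_S^\perp$, we get $\Psi E=0$. By Propositions \ref{prop.ff} and \ref{prop.rat} and Lemma \ref{lem.ker}, it only remains to show that $E=0$ in case (a).

The kernels of the maps $\cO\to i_*\cO_y$ form a family over the connected curve $Y$, so they all lie in $S$. Hence $\RHom(i_*\cO_y,E)=0$ for all $y$. Consider the natural map $i_*\cO_y\to\w^{-1}i_*\cO_y$ between simple objects. It is either zero or an isomorphism, and in both cases $\w^{-1}i_*\cO_y$ is killed by $I$. By duality, then, $\RHom(E,i_*\cO_y)=0$ for all $y$. So $Li^*E=0$, and $\w E\cong E$ by \eqref{eq.restr}.

Let $\sf C$ be the subcategory generated by $\cO$ and $\Phi(\cO_S^\perp)$. It is right admissible. We have shown that $\w E\cong E$ for each $E\in{\sf C}^\perp$, so by duality ${\sf C}^\perp$ is also left orthogonal to $\sf C$. Hence $\Db(X)={\sf C}\oplus{\sf C}^\perp$. Each $\cO(n)$ is indecomposable and not torsion, so it lies in $\sf C$. It follows that ${\sf C}^\perp=0$.
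\end{proof}

\section{The function field of $X$}

We will transport the functor $\rho\Phi$ from $S$ to $\PP^2$. There it is given by a map $x$ as in Proposition \ref{prop.recog}, and the sheaf $\cN$ supplies the matrix $M$.

\subsection{Rational curves}

\begin{lem}\label{lem.P1}
For every morphism $\gamma:\PP^1\to S$ we have $\rho\Phi(R\gamma_*\cO(-1))=0$.
\end{lem}

\begin{proof}
Put $\cE=\gamma^*\cF$. In this proof all twists are by line bundles on $\PP^1$, except in $A(-j)$. By \eqref{eq.rank}, the complex $\RG(\PP^1,\cE(-1))$ has rank zero. So it suffices to show that $H^0(\PP^1,\cE(-1))=0$.

If not, some homogeneous component $\cE_j$ has a subbundle $\cO(k)$ with $k\ge1$. The fibers of $\cE$ are torsion-free, so the map $A(-j)\otimes\cO(k)\to\cE$ is injective on each fiber. Its cokernel $\cT$ is a family of torsion objects, and
$$0=k+\rank\RG(\PP^1,\cT(-1)).$$
The sequences $0\to\cT(m-1)\to\cT(m)\to\cT_t\to0$ show that $\rho\,\RG(\PP^1,\cT(m))$ does not depend on $m$. For $m\gg0$ there is no $H^1$. So the rank on the right is non-negative, a contradiction.
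\end{proof}

\subsection{Passing to the plane}

\begin{lem}\label{lem.plane}
There are birational morphisms $\pi:\widetilde S\to S$ and $\tau:\widetilde S\to\PP^2$, with $\widetilde S$ smooth and projective, and a sheaf $\widetilde\cN$ on $\widetilde S$, such that $R\pi_*\widetilde\cN=\cN$ and $R\tau_*\widetilde\cN$ is a sheaf with a resolution
\begin{equation}\label{eq.ulrich}
0\longrightarrow\cO_{\PP^2}(-2)^3\stackrel{M}{\longrightarrow}\cO_{\PP^2}(-1)^3\longrightarrow R\tau_*\widetilde\cN\longrightarrow0 .
\end{equation}
\end{lem}

\begin{proof}
Call a sheaf on a surface {\sf good} if it has one-dimensional support, no cohomology, and first Chern class $-K$. A good sheaf is pure, and $\cN$ is good.

Let $\pi$ be the blow-up of a point $z$ in the support of $\cN$, with exceptional curve $e$. Then $L\pi^*\cN=\pi^*\cN$ is a pure sheaf. By duality,
$$\Hom(\cO_e(-1),\pi^*\cN)\cong\Ext^1(\cN,\cO_z)^*\ne0 .$$
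A non-zero map $\cO_e(-1)\to\pi^*\cN$ is injective. Its cokernel is good and has direct image $\cN$.

If $S$ does not already map birationally to $\PP^2$, it maps birationally to a Hirzebruch surface $\FF_n$ with $n\ne1$. The anticanonical class of $\FF_n$ is not a multiple of a section. So we can choose $z$ where $S\to\FF_n$ is a local isomorphism and, if $n>0$, with image off the negative section. The blow-up then maps birationally to $\FF_{n-1}$, or to $\FF_1$ if $n=0$. Repeating this, we reach a surface $\widetilde S$ with a birational morphism $\tau$ to $\PP^2$, and a good sheaf $\widetilde\cN$ with $R\pi_*\widetilde\cN=\cN$.

The Leray spectral sequence gives $H^0(R^1\tau_*\widetilde\cN)=0$, so $R^1\tau_*\widetilde\cN=0$. Thus $\tau_*\widetilde\cN$ is a good sheaf on $\PP^2$. A sheaf on $\PP^2$ with one-dimensional support of degree three and no cohomology has a resolution \eqref{eq.ulrich} \cite[Sect.~1]{Be}.
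\end{proof}

\subsection{Proof of Theorem \ref{thm.main1}}
Put $\widetilde\Theta=\rho\,\Phi\,R\pi_*$ and $\Theta=\widetilde\Theta\,L\tau^*$.

\smallskip
{\it Step 1: $\widetilde\Theta\cong\Theta\,R\tau_*$.}
By Lemma \ref{lem.P1}, $\widetilde\Theta$ kills $R\gamma_*\cO(-1)$ for every $\gamma:\PP^1\to\widetilde S$. Let $\tau_1$ be the contraction of a $(-1)$-curve $e$. The cone of $L\tau_1^*R\tau_{1*}N\to N$ is a sum of shifts of $\cO_e(-1)$ \cite{Or}. So $\widetilde\Theta\cong\widetilde\Theta\,L\tau_1^*R\tau_{1*}$. Maps from $\PP^1$ lift along $\tau_1$, so $\widetilde\Theta L\tau_1^*$ again kills every $R\gamma_*\cO(-1)$.

The claim follows by induction on the number of contractions in $\tau$. The induction also shows that $\Theta(\cO_\ell(-1))=0$ for each line $\ell\subset\PP^2$.

\smallskip
{\it Step 2: the map $x$.}
We have $\Theta(\cO_{\PP^2})=\rho\Phi(\cO_S)=0$. At a general point $p\in\PP^2$ we have $\Theta(\cO_p)\cong D$, since each $F_t$ has rank one. Hence $\Theta(\cO_\ell)\cong D$ and $\Theta(\cO_{\PP^2}(-1))\cong D[-1]$.

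Let $V=H^0(\cO_{\PP^2}(1))$. Each non-zero $v\in V$ induces an isomorphism $\Theta(\cO_{\PP^2}(-2))\to\Theta(\cO_{\PP^2}(-1))$. After choosing bases, this is right multiplication by an element $x(v)\in D$. We choose the bases so that $x(v_0)=1$ for some $v_0$. Let $D'\subset D$ be the division algebra generated by $x(V)$.

The functor $\Theta$ has a kernel, namely the complex $R\tau_*\pi^*\rho(\cF)$ of sheaves with an action of $D$. By Beilinson's theorem \cite{Bei}, $\Theta$ is therefore given by tensoring with the complex of bimodules
$$\Theta\big(\cO_{\PP^2}\oplus\cO_{\PP^2}(-1)\oplus\cO_{\PP^2}(-2)\big)$$
over the Beilinson algebra. This complex has cohomology in only one degree, and the structure constants of that bimodule are the $x(v)$. So there is a functor $\Theta'$, with values in complexes of $D'$-vector spaces, such that
\begin{equation}\label{eq.descent}
\Theta\cong D\otimes_{D'}\Theta' .
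\end{equation}

\smallskip
{\it Step 3: $D'=D$.}
Let $G\in X$ have no higher cohomology, and let $C$ be the cone of $\Phi\Psi G\to G$. Then $\Psi C=0$ and $\RHom(\cO,C)=H^0(G)$. By Lemma \ref{lem.ker},
\begin{equation}\label{eq.counit}
H^0(\rho\Phi\Psi G)\cong\rho(G)\quad\text{naturally in $G$, and}\quad H^{-1}(\rho\Phi\Psi G)\cong H^0(G)\otimes D .
\end{equation}
By Step 1, $\rho\Phi\cong\Theta\,R\tau_*L\pi^*$.

Choose $n$ such that $\cO(m)$ has no higher cohomology for $m\ge n$. By \eqref{eq.descent} and \eqref{eq.counit}, each $\rho(\cO(m))=Q_m$ with $m\geq n$ contains a one-dimensional $D'$-subspace $D'u_m$, and these subspaces are preserved by all morphisms between the $\cO(m)$. This means that $u_nA_{m-n}\subset D'u_m$. So $u_nab^{-1}u_n^{-1}\in D'$ for all non-zero $a,b\in A_{m-n}$.

Every element of $D$ is such a fraction $ab^{-1}$ for some $m$. Conjugation by $u_n$ is an automorphism of $D$. Hence $D'=D$.

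\smallskip
{\it Step 4.}
Taking $G=\cO$ in \eqref{eq.counit} shows that $\rho\Phi(\cN)\ne0$. By Lemma \ref{lem.plane} and Step 1,
$$\rho\Phi(\cN)=\widetilde\Theta(\widetilde\cN)=\Theta(R\tau_*\widetilde\cN).$$
So $\Theta$ does not take the first map in \eqref{eq.ulrich} to an isomorphism. Writing that map as right multiplication by $M$ on row vectors, this says that $x(M)$ is not invertible. The determinant of $M$ is non-zero because the map is injective. By Step 3 the ratios of elements of $x(V)$ generate $D$. Proposition \ref{prop.recog} now shows that $D$ is the function field of a quantum plane. \qed

\end{document}
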